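\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Alc}{\mathrm{Alc}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ind}{\mathrm{ind}\,}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\otimes}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
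\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Conjugacy classes and the unitary dual\\ of quantum real Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_\R$ be a non-compact simple real form of a simply connected complex group, and let $G_{\R,q}$, $0<q<1$, be its quantization. This is the Drinfeld double of a compact quantum group if $G_\R$ is complex, and De Commer's double of a quantum symmetric pair in general. We prove a Jordan decomposition for its representations. The category of $G_{\R,q}$-modules of finite length is a direct sum, over conjugacy classes of compact elements $t$, of the categories of Harish-Chandra modules with real infinitesimal character over the classical centralizers $Z_{G_\R}(t)$. The equivalence preserves and reflects unitarity. It determines the unitary dual of $G_{\R,q}$ in terms of classical unitary duals, for all types and all $q$.
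\end{abstract}

{\small \underline{AMS classification codes}: 17B37, 22E46, 46L67.}
\newpage
\tableofcontents
\newpage

\section{Introduction}
The subject of this paper is the unitary dual of a quantized non-compact simple Lie group. We express it through classical unitary duals, for every real or complex simple Lie algebra and every $0<q<1$. The answer is organized by equivariant vector bundles on conjugacy classes.

A complex group with maximal compact subgroup $K$ is quantized as the Drinfeld double of the compact quantum group $K_q$, \cite{PW,VY}. At $q=1$ the double becomes the crossed product $C(K)\rtimes K$. Its irreducible representations are the spaces of sections of irreducible equivariant vector bundles on the conjugacy classes of $K$. Mudrov \cite{M} quantized such bundles for the classical series, as spaces of linear maps between modules of highest weight. The hard case in that work is a class whose centralizer is not a Levi subgroup, because the centralizer is then not available as a quantum subgroup.

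The same classes are the obstacle in the unitary theory. The unitary dual of the quantum Lorentz group was found by Pusz \cite{P}. Irreducible admissible modules over a general double are known from the work of Joseph and Letzter, see \cite{VY}. Arano \cite{A1,A2} proved property (T) in higher rank and matched unitarity with its classical counterpart for parameters with small imaginary part. This settles type $A$, but in the other types it leaves out the non-Levi classes. Real groups were quantized by De Commer \cite{DC} by means of Letzter's quantum symmetric pairs, and the unitary dual of quantum $SL(2,\R)$ was computed by De Commer and Dzokou Talla \cite{DD1}. We know of no other real form for which it has been found.

Our result is as follows. Let $\af$ be a Cartan subspace of $G_\R$ and $\Alc\subset\af$ the closed fundamental alcove of the restricted root system. For $H\in\Alc$, let $L_H$ be the centralizer of $t=e^{2\pi iH}$ in $G_\R$. We construct a bijection
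$$
\widehat{G_{\R,q}}\;\simeq\;\bigsqcup_{H\in\Alc}\bigl\{N\in\widehat{L_H}\ \big|\ N\mbox{ has real infinitesimal character}\bigr\},
$$
where the hat denotes the unitary dual. The representation attached to $(H,N)$ is a flat quantization of a vector bundle with fiber $N$ on the $K$-conjugacy class of $t$. The bijection comes from an equivalence between categories of modules of finite length, unitary or not. In particular, both the admissible and the unitary dual are independent of $q$. As an application we show that $G_{\R,q}$ has property (T) exactly when $G_\R$ has it. The statement is modelled on the reduction to real infinitesimal character for affine Hecke algebras, due to Lusztig \cite{Lu} and to Barbasch and Moy \cite{BM}.

Our tool is an ordinary differential equation on the interval $(0,\pi)$, built from a trigonometric $r$-matrix twisted by $t$. For $t=1$ it is the cyclotomic Knizhnik--Zamolodchikov (KZ) equation of \cite{E}, with the module $N$ placed at an imaginary point. The use of cyclotomic KZ equations for quantization of homogeneous spaces goes back to Enriquez and Etingof \cite{EE}. Their relation to quantum symmetric pairs is due to De Commer, Neshveyev, Tuset and Yamashita \cite{DNTY1,DNTY2}. The equation enters the proof in three ways.

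First, its parallel transport defines the quantization of $N$. The coefficient is skew-adjoint on the real line when $N$ is unitary, so unitarity is built into the construction.

Second, the equation extends to the complex plane, where its solutions grow slowly if the infinitesimal character is real. A Liouville argument then shows that quantization creates no new submodules.

Third, the equations for the principal series of all the groups $L_H$ are gauge equivalent to members of one family. The Weyl groups of the $L_H$ generate an affine Weyl group, so characters are periodic in this family. This yields finiteness over the center and shows that no representation is missed.

We do not compute any new classical unitary dual. For Hermitian $G_\R$ the quantization admits one more parameter, and we consider only its standard value.

\section{Preliminaries}
Throughout, $0<q<1$ and $q=e^{\pi i\kappa}$ with $\kappa\in i\R$. We write $q^D=e^{\pi i\kappa D}$.

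\subsection{Symmetric pairs and conjugacy classes}
Let $U$ be a compact simply connected Lie group with Lie algebra $\mathfrak u$, and let $G$ and $\g$ be their complexifications. Fix an involution $\theta\neq\mathrm{id}$ of $U$. Put $K=U^\theta$ and let $\g=\kk\oplus\p$ be the decomposition into eigenspaces of $\theta$. We assume that the real form $G_\R=K\exp(\p\cap i\mathfrak u)$ has a simple Lie algebra. Complex groups correspond to $U=K\times K$ with $\theta$ the flip.

Normalize the invariant form on $\g$ so that short roots have squared length $2$. For a non-degenerate subspace $\mathfrak s\subset\g$, let $\Omega^{\mathfrak s}\in\mathfrak s\tp\mathfrak s$ be the inverse form and $C^{\mathfrak s}$ its image in $U(\g)$. Set $\Omega=\Omega^\g$, $C=C^\g$ and $\Omega^\theta=\Omega^\kk-\Omega^\p$. Subscripts indicate the modules on which an element acts. The twist of a $\g$-module $V$ by $\theta$ is denoted by $V^\theta$. Finite-dimensional $U$-modules and $K$-modules are equipped with invariant inner products.

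Choose a maximal Abelian subspace $\af\subset\p\cap i\mathfrak u$ and identify it with its dual. Let $\Sigma^+$ be a system of positive restricted roots and $M$ the centralizer of $\af$ in $K$. The alcove
$$
\Alc=\{H\in\af\mid 0\leqslant\beta(H)\leqslant1\ \mbox{ for all }\beta\in\Sigma^+\}
$$
is a fundamental domain for the affine Weyl group generated by the reflections in its walls. The translations in this group form a lattice of vectors $H_1$ with $e^{2\pi iH_1}=1$. For $H\in\Alc$ we put
$$
x=e^{\pi iH},\qquad t=x^2.
$$
Every double coset in $K\backslash U/K$ contains exactly one such $x$, \cite[Ch.~VII]{He}.

Denote by $G^t$, $L_H$ and $K_H$ the centralizers of $t$ in $G$, $G_\R$ and $K$. Then $L_H$ is the group of real points of the connected reductive group $G^t$, and $K_H$ is its maximal compact subgroup. The Lie algebra of $G^t$ splits under $\theta$ as $\lf=\kk_H\oplus\p_H$. Since $\theta(x)=x^{-1}$, the map $k\mapsto x^{-1}kx$ is an automorphism of $K_H$. For a $K$-module $Y$, we write $Y^x$ for the space $Y$ on which $k\in K_H$ acts as $x^{-1}kx$.

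\subsection{Harish-Chandra modules}
An infinitesimal character of $\lf$ is called real if it lies in the real span of the weights of $G$. Let $\HC(L_H)$ be the category of $(\lf,K_H)$-modules of finite length whose simple subquotients have real infinitesimal characters.

Let $\n_H\subset\lf$ be the sum of the root spaces of the roots $\beta\in\Sigma^+$ with $\beta(H)=0$ and of the roots $-\beta$ with $\beta(H)=1$. These are the restricted roots of $\lf$ that are positive on $H'-H$, for $H'$ in the interior of $\Alc$. Thus $M$, $\af$ and $\n_H$ define a minimal parabolic subgroup of $L_H$. For $\delta\in\widehat M$ and $\nu\in\af_\C$, let $I_H(\delta,\nu)$ be the corresponding normalized principal series. Evaluation at the unit is an $M$-map $\mathrm{ev}\colon I_H(\delta,\nu)\to\delta$ with
\begin{equation}\label{ev}
\mathrm{ev}\circ\n_H=0,\qquad \mathrm{ev}\circ h=(\nu+\rho_H)(h)\,\mathrm{ev}\quad(h\in\af),
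\end{equation}
where $\rho_H$ is the half-sum of the roots in $\n_H$. It identifies $(E\tp I_H(\delta,\nu))^{K_H}$ with $(E\tp\delta)^M$ for every $K_H$-module $E$. We also use the jet module $I_H(\delta,\nu)_k$. It is obtained by replacing the character $\nu$ with the quotient of $S(\af_\C)$ by the $k$-th power of the maximal ideal of $\nu$.

The following facts are classical, see \cite{W,SV,Ko}.
\begin{enumerate}
\item[(a)] The module $I_H(\delta,\nu)$ has finite length and infinitesimal character $\lambda_\delta+\nu$, with $\lambda_\delta$ real. It is irreducible for generic real $\nu$.
\item[(b)] If $k\in K_H$ normalizes $\af$, then $I_H(\delta,\nu)$ and $I_H(k\delta,k\nu)$ have the same composition factors.
\item[(c)] Every simple $(\lf,K_H)$-module embeds in some $I_H(\delta,\nu)$.
\item[(d)] The category $\HC(L_H)$ is stable under tensor product with finite-dimensional $G$-modules and under Hermitian duality $N\mapsto N^h$.
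\end{enumerate}
The next lemma goes back to Harish-Chandra; compare the appendix of \cite{M}.

\begin{lemma}\label{resfin}
Let $E,E'$ be finite-dimensional $K_H$-modules and $u\in(\Hom(E,E')\tp U(\lf))^{K_H}$. If $u$ kills $(E\tp N)^{K_H}$ for all simple rational $G^t$-modules $N$, then it does so for all $(\lf,K_H)$-modules $N$.
\end{lemma}
\begin{proof}
The functor $N\mapsto(E\tp N)^{K_H}$ is represented by $P=U(\lf)\tp_{U(\kk_H)}E^*$. The module $P$ is the continuous dual of the space of formal sections, at the base point, of the bundle with fiber $E$ over $G^t/(K_H)_\C$. This variety is affine, so regular sections are dense among formal ones. They form a sum of simple rational $G^t$-modules. Hence the homomorphisms from $P$ to such modules have zero common kernel, which is the assertion.
\end{proof}

\subsection{Definition of quantum real groups}
Let $\Cc$ be the category of finite-dimensional unitary modules of type 1 over the compact form of $U_q(\g)$. Let $U_q(\kk)\subset U_q(\g)$ be Letzter's $*$-invariant coideal subalgebra with the standard parameters, \cite{Le,DM}. The matrix coefficients with one $U_q(\kk)$-invariant leg span a $*$-subalgebra $\Bc$ of the quantized function algebra on $U$. It is multiplicity free, has the same highest weights as the algebra of regular functions on $U/K$, and has no zero divisors. The $U_q(\kk)$-submodules of objects of $\Cc$ form a right module $C^*$-category $\Mc$ over $\Cc$, generated by the trivial module $\one$. Its ind-completion $\ind\Mc$ is the category of $\Bc$-modules in $\ind\Cc$, \cite{DY,N}.

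A module over $G_{\R,q}$ is an object $E\in\ind\Mc$ with an action of $\Bc$ that obeys the cross relations of the Drinfeld double, \cite{DC,DD2}. Equivalently, it is a $\Bc$-bimodule in $\ind\Cc$, or a module functor $F\colon\Mc\to\ind\Mc$. Here $E=F(\one)$. An invariant vector $\one\to V$ is sent by $F$ to a map $E\to E\tp V$, whose matrix entries give the action of $\Bc$. This action is a $*$-representation exactly when the module functor is unitary. We work with functors.

\begin{definition}
A $G_{\R,q}$-module is a linear functor $F\colon\Mc\to\ind\Mc$ with natural isomorphisms $c_{X,V}\colon F(X\tp V)\to F(X)\tp V$ such that $c_{X,\one}=\mathrm{id}$ and
\begin{equation}\label{pent}
c_{X,V\tp W}\circ F(\Psi_{X,V,W})=\Psi_{F(X),V,W}\circ(c_{X,V}\tp1)\circ c_{X\tp V,W},
\end{equation}
where $\Psi$ is the associator of $\Mc$. It is a unitary representation if its multiplicity spaces are Hilbert spaces, $F$ preserves adjoints, and all $c_{X,V}$ are unitary.
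\end{definition}

Let $\HC_q$ be the category of $G_{\R,q}$-modules of finite length. For a complex group, $\Mc$ is the representation category of $K_q$ regarded as a bimodule category over itself. Then the definition gives the unitary Drinfeld center, that is, the unitary representations of the double of $K_q$, \cite{NY}.

\subsection{Cyclotomic KZ equations}
For a $K$-module $X$ and a $\g$-module $V$ put
$$
D_{X,V}=2\Omega^\kk_{XV}+C^\kk_V=C^\kk_{X\tp V}-C^\kk_X .
$$
The cyclotomic KZ system on $X\tp V_1\tp\dots\tp V_n$ reads
\begin{equation}\label{KZ}
\frac{\partial f}{\partial w_j}=\kappa\Bigl(\frac{D_{X,V_j}}{w_j}+\sum_{k\neq j}\Bigl(\frac{\Omega_{jk}}{w_j-w_k}+\frac{\Omega^\theta_{jk}}{w_j+w_k}\Bigr)\Bigr)f .
\end{equation}
It is flat for arbitrary modules and commutes with $K$, \cite{E}. It does not change when a pair $(V_j,w_j)$ is replaced with $(V_j^\theta,-w_j)$.

Suppose that the coefficient of an equation $f'=\kappa Af$ has a simple pole, with a diagonalizable residue $D$ of real spectrum. As $\kappa$ is imaginary, there is no resonance. In a local coordinate $w$ the solutions are $g(w)w^{\kappa D}\xi$, where $g$ is holomorphic and $g(0)=1$. We call $\xi$ the regularized value of the solution. Transport between two poles always refers to regularized values.

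Drinfeld's category consists of finite-dimensional $U$-modules with the KZ associator. Its braiding is the flip composed with $q^\Omega$, and it is braided equivalent to $\Cc$, \cite{KL,NT}. Finite-dimensional $K$-modules form a module $C^*$-category over it, \cite{E,DNTY1}. The action is the usual tensor product. The associator $\Psi$ is the transport of (\ref{KZ}) for $n=2$ from $w_1/w_2=0$ to $w_1/w_2=1$, in the local coordinates $w_1/w_2$ and $1-w_1/w_2$.

\begin{propn}\label{models}
This pair of categories is unitarily equivalent to $(\Cc,\Mc)$, by an equivalence that preserves highest weights and the object $\one$.
\end{propn}
\noindent
In Appendix \ref{App} we deduce this from its formal version, which is proved in \cite{DNTY2}. From now on $\Cc$ and $\Mc$ stand for the KZ categories.

A functor $F$ is determined by its multiplicity spaces
$$
F[X,Y]=(F(X)\tp Y)^K,\qquad X,Y\in\Mc,
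$$
and $c$ amounts to natural isomorphisms $F[X\tp V,Y]\to F[X,V\tp Y]$. We call $F$ admissible if all these spaces are finite dimensional. By a \emph{word} we mean a linear combination of compositions of the maps $c^{\pm1}$ and of maps induced by $K$-morphisms in either variable. By naturality, $\Psi_{F(X),V,W}$ is induced by a $K$-morphism in the second variable. So (\ref{pent}) is an identity between words.

\section{Quantization of Harish-Chandra modules}
\subsection{The unit class}
Let $N$ be an admissible $(\g,K)$-module. Put $\Q_0(N)(X)=X\tp N$. Consider (\ref{KZ}) with $V$ at a variable point $w$ and $N$ at the fixed point $i$:
\begin{equation}\label{eq0}
\frac{df}{dw}=\kappa\Bigl(\frac{D_{X,V}}w+\frac{\Omega_{VN}}{w-i}+\frac{\Omega^\theta_{VN}}{w+i}\Bigr)f .
\end{equation}
This equation restricts to the finite-dimensional spaces $(X\tp V\tp Y\tp N)^K$. Define $c_{X,V}$ as its transport along the positive axis from $0$ to $\infty$, in the coordinates $w$ and $1/w$.

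\begin{propn}\label{unit}
$\Q_0(N)$ is a $G_{\R,q}$-module.
\end{propn}
\begin{proof}
We follow Drinfeld's proof of the pentagon identity. Place $V$ and $W$ at $0<w_1<w_2<\infty$ and keep $N$ at $i$. Blow up the corners $w_1=w_2=0$ and $w_1=w_2=\infty$ of this triangle. The result is a pentagon, near which the singular divisor has normal crossings. The residues are real combinations of Casimir operators on finite-dimensional modules. As normal coordinates we use monomials in $w_1$, $w_2$, and the function $1-w_1/w_2$.

The transports along the two exceptional sides are $\Psi_{X,V,W}\tp1$ and $\Psi_{X\tp N,V,W}$. Along the sides $w_1=0$, $w_2=\infty$ and $w_1=w_2$ they are $c_{X\tp V,W}$, $c_{X,V}\tp1$ and $c_{X,V\tp W}$. The last claim uses $D_{X,V}+D_{X,W}+\Omega_{VW}+\Omega^\theta_{VW}=D_{X,V\tp W}$. Flatness now gives (\ref{pent}).
\end{proof}

Substitute $w=\tan\frac s2$ and eliminate $\Omega^\kk_{VN}$ by $K$-invariance. Then (\ref{eq0}) becomes $df/ds=\kappa Af$ on $(0,\pi)$, with
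\begin{equation}\label{A0}
A(s)=\Omega^\kk_{VX}\cot\tfrac s2+\Omega^\kk_{VY}\cot\tfrac{s-\pi}2+C^\kk_V\cot s+i\,\Omega^\p_{VN}.
\end{equation}
In this form the equation extends to the other classes.

\subsection{General classes}
Fix $H\in\Alc$. For $0<b<1$, let $\Omega^b$ be the component of $\Omega$ whose first leg has $\Ad_t$-eigenvalue $e^{2\pi ib}$. Consider the trigonometric $r$-matrix, cf. \cite{BD},
$$
r(s)=\frac12\,\Omega^\lf\cot\frac s2+\sum_{0<b<1}\frac{e^{i(b-\frac12)s}}{2\sin\frac s2}\,\Omega^b .
$$
It is $G^t$-invariant and has residue $\Omega$ at $0$. The flip, $\theta\tp\theta$ and $*\tp*$ all send $\Omega^b$ to $\Omega^{1-b}$. Therefore
\begin{equation}\label{rsym}
r(s+2\pi)=(\Ad_t\tp1)r(s),\qquad -r(-s)=r_{21}(s)=(\theta\tp\theta)r(s),\qquad r(s)^{*\tp*}=r(\bar s).
\end{equation}
Let $\mu$ denote the multiplication in $U(\g)$. For any $\g\tp\g$-valued function $r$ set
$$
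B[r](s)=\bigl((1\tp(1+\theta))r(s)\bigr)_{VX}+\bigl((1\tp(1+\theta)\Ad_x^{-1})r(s-\pi)\bigr)_{VY}+\bigl(\mu(1\tp\theta)r(2s)\bigr)_V .
$$
Given an admissible $(\lf,K_H)$-module $N$, define
\begin{equation}\label{AH}
A(s)=B[r](s)+\tfrac12C_V\cot s+i\,\Omega^{\p_H}_{VN}.
\end{equation}
This operator acts on $(X\tp V\tp Y^x\tp N)^{K_H}$. For $H=0$ it is (\ref{A0}).

\begin{lemma}\label{Aprop}
\begin{enumerate}
\item The poles of $A$ are simple and lie in $\pi\Z$. The residues at $0$ and $\pi$ are $D_{X,V}$ and $x_VD_{Y,V}x_V^{-1}$.
\item One has $A(s+2\pi)=t_VA(s)t_V^{-1}$. Replacing $V$ with $V^\theta$ turns $A(s)$ into $-A(-s)$.
\item For real $s$, the operators $A(s)$ for $N$ and for $N^h$ are adjoint.
\item If $N\in\HC(L_H)$, then $A(s)$ has uniform limits as $\mathrm{Im}\,s\to\pm\infty$. Both limits have imaginary spectrum.
\end{enumerate}
\end{lemma}
\begin{proof}
The residue at $0$ is $2\Omega^\kk_{VX}+\frac12(C^\kk-C^\p+C)_V=D_{X,V}$. The rest of 1) and 2) follows term by term from (\ref{rsym}), the invariance of $r$ under $x$, and the relation $\theta\Ad_x=\Ad_x^{-1}\theta$.

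By (\ref{rsym}), the tensor $(1\tp\theta)r(2s)$ is symmetric, and all three terms of $B[r](s)$ are self-adjoint for real $s$. An element of $\p_H\cap i\mathfrak u$ is self-adjoint on $V$ and skew-adjoint for the pairing of $N$ with $N^h$. This proves 3).

As $\mathrm{Im}\,s\to+\infty$, we have $r(s)\to-\frac i2\Omega^\lf$. Hence $A(s)$ tends to
$$
-i\bigl(\Omega^{\kk_H}_{VX}+\Omega^{\kk_H}_{VY^x}\bigr)-\tfrac i2\bigl(C^{\kk_H}-C^{\p_H}+C\bigr)_V+i\,\Omega^{\p_H}_{VN}
=\tfrac i2\bigl(C^\lf_{V\tp N}-C^\lf_N-C_V\bigr),
$$
where the equality holds on $K_H$-invariants. The three Casimir operators commute, and they have real spectra by (d). The other limit follows from 2).
\end{proof}

\begin{definition}
The quantization of $N$ is the functor $\Q_H(N)$ with multiplicity spaces
$$
\Q_H(N)[X,Y]=(X\tp Y^x\tp N)^{K_H}.
$$
Its structure map $c_{X,V}$ is the transport of $f'=\kappa Af$ from $0$ to $\pi$, in the coordinates $\tan\frac s2$ and $\cot\frac s2$, followed by $x_V^{-1}$.
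\end{definition}

The assignment $N\mapsto\Q_H(N)$ is exact and faithful. At $\kappa=0$ the structure map is just $x_V^{-1}$. Then $\Q_H(N)$ is the equivariant vector bundle with fiber $N$ on the $K$-orbit of $x$ in $U/K$. The map $uK\mapsto u\theta(u)^{-1}$ identifies this orbit with the $K$-conjugacy class of $t$. The identity (\ref{pent}) remains to be checked, and we obtain it from the principal series.

\subsection{Principal series}
\begin{propn}\label{ps}
Evaluation at the unit gives an isomorphism
$$
\Q_H\bigl(I_H(\delta,\nu)\bigr)\simeq\Q_0\bigl(I_0(\delta,\nu-H/\kappa)\bigr)
$$
that respects the maps $c$. The same holds for jet modules.
\end{propn}
\begin{proof}
On both sides the multiplicity spaces become $(X\tp Y\tp\delta)^M$. Choose a basis of $\n_H$ consisting of real root vectors $e$, such that the vectors $f=-\theta e$ form the dual basis. Put $p=(e+f)/\sqrt2$ and $k=(e-f)/\sqrt2$. With sums taken over this basis,
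$$
\Omega^{\p_H}=\Omega^\af+\sum p\tp p,\qquad \sum pk=\tfrac12\sum(e^2-f^2)-\rho_H .
$$
By (\ref{ev}), $\mathrm{ev}\circ p=-\mathrm{ev}\circ k$. On invariants, $-k_N=k_X+k_V+k_{Y^x}$. Hence evaluation transforms $\Omega^{\p_H}_{VN}$ into
$$
\nu_V+\sum\bigl(p_Vk_X+p_Vk_{Y^x}+\tfrac12(e^2-f^2)_V\bigr)=\nu_V+B[\varrho],\qquad \varrho=\tfrac12\sum(f\tp e-e\tp f).
$$
So $A$ becomes $B[\tilde r_H]+\frac12C_V\cot s+i\nu_V$, where $\tilde r_H=r+i\varrho$.

Now let $e$ run over a basis of $\n_0$ of the same kind. Write $b=\beta(H)$, where $\beta$ is the root of $e$, and let $\mathfrak z$ be the centralizer of $\af$ in $\g$. Then
$$
\tilde r_H(s)=\frac12\,\Omega^{\mathfrak z}\cot\frac s2+\sum\frac{e^{i(b-\frac12)s}\,e\tp f+e^{-i(b-\frac12)s}\,f\tp e}{2\sin\frac s2}.
$$
For $0<b<1$ this is the definition of $r$. For $b=0$ and $b=1$ it follows from the choice of $\n_H$ and the identity $e^{\pm is/2}/\sin\frac s2=\cot\frac s2\pm i$.

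Thus $\tilde r_H(s)=(\Ad_{e^{isH}}\tp1)\tilde r_0(s)$. This tensor is $\af$-invariant, and $\theta(H)=-H$. Therefore each of the three terms of $B[\tilde r_H](s)$ is obtained from the corresponding term for $H=0$ by conjugation with $e^{isH_V}$. It follows that multiplication by $e^{isH_V}$ takes the solutions for $I_0(\delta,\nu-H/\kappa)$ to the solutions for $I_H(\delta,\nu)$. It preserves regularized values at $0$ and multiplies those at $\pi$ by $x_V$. Hence the two maps $c$ coincide. The calculation is the same when $\nu$ is a tuple of commuting operators.
\end{proof}

\begin{lemma}\label{principle}
Fix $H$ and a word whose $K$-morphisms depend analytically on $\kappa\in i\R$. Suppose that it vanishes on $\Q_H(N)$ for all simple rational $G^t$-modules $N$ and all $\kappa\neq0$. Then it vanishes on $\Q_H(N)$ for every admissible $N$.
\end{lemma}
\begin{proof}
In the absence of resonance, the transport is analytic in $\kappa\in i\R$. Its Taylor coefficients at $\kappa=0$ are regularized iterated integrals of $A$. The function $A$ takes values in a finite-dimensional subspace of $(\End(X\tp V\tp Y^x)\tp U(\lf))^{K_H}$ and does not depend on $N$. So each Taylor coefficient of the word is an element $u$ to which Lemma \ref{resfin} applies.
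\end{proof}

\begin{corollary}
$\Q_H(N)$ is a $G_{\R,q}$-module for every admissible $(\lf,K_H)$-module $N$.
\end{corollary}
\begin{proof}
By Propositions \ref{unit} and \ref{ps}, the identity (\ref{pent}) holds for the principal series, for all imaginary $\kappa\neq0$. By (c) it holds for all simple modules. Apply Lemma \ref{principle}.
\end{proof}

\section{Submodules and invariant forms}
\subsection{A Liouville lemma}
The following statement is an elementary instance of the stability principle for parabolic bundles of Mehta and Seshadri \cite{MS}.

\begin{lemma}\label{liouville}
Let $E$ be a finite-dimensional space and $\tau\in GL(E)$ a diagonalizable operator with eigenvalues of modulus $1$. Let $A$ be a meromorphic $\End(E)$-valued function such that
\begin{enumerate}
\item its poles are simple and lie in $\pi\Z$, and its residues have real spectrum;
\item $A(s+2\pi)=\tau A(s)\tau^{-1}$;
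\item it has uniform limits with imaginary spectrum as $\mathrm{Im}\,s\to\pm\infty$.
\end{enumerate}
Let $S\subset\C\times E$ be a holomorphic subbundle that is preserved by $\frac d{ds}-\kappa A$ and satisfies $S_{s+2\pi}=\tau S_s$. Then $S_s$ is independent of $s$.
\end{lemma}
\begin{proof}
The hypotheses pass to exterior powers, so we may assume that $S$ is a line bundle. The residues at $0$ and $\pi$ act on $S_0$ and $S_\pi$ by real scalars $d_0$ and $d_1$. Subtract from $A$ the scalar function $\frac{d_0}2\cot\frac s2+\frac{d_1}2\cot\frac{s-\pi}2$. The hypotheses persist, and the connection on $S$ now has no poles. Hence $S$ is spanned by an entire solution $g$, and $g(s+2\pi)=\gamma\tau g(s)$ for a constant $\gamma$.

Put $y=\mathrm{Im}\,s$. We have $\partial_yg=i\kappa Ag$, and $i\kappa$ is real. By 3), $g=O(e^{\varepsilon|y|})$ in the strip $0\leqslant\mathrm{Re}\,s\leqslant2\pi$, for every $\varepsilon>0$.

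The component of $g$ with $\tau$-eigenvalue $\tau_j$ has a Fourier expansion $\sum a_\alpha e^{i\alpha s}$, over the numbers $\alpha$ with $e^{2\pi i\alpha}=\gamma\tau_j$. The growth estimate forces $a_\alpha=0$ unless $\mathrm{Re}\,\alpha=0$. In that case $e^{2\pi i\alpha}$ is positive, so it equals $|\gamma|$. Thus the same $\alpha$ occurs for all $j$, and $g(s)=e^{i\alpha s}g(0)$.
\end{proof}

\subsection{Submodules of quantized modules}
We assemble the functors $\Q_H$ into one functor $\Q$ on $\bigoplus_H\HC(L_H)$. An object $N=(N_H)$ of this sum has finitely many non-zero components.

\begin{thm}\label{sub}
Every submodule of $\Q(N)$ has the form $\Q(N')$ for a subobject $N'\subset N$.
\end{thm}
\begin{proof}
Let $F'$ be a submodule of $F=\Q(N)$. Fix $X,V,Y$ and put $E=F[X\tp V,Y]$. Let $A$, $x_V$ and $\tau=t_V$ act on $E$ as direct sums over $H$. Consider the subspaces
$$
E_0=F'[X\tp V,Y],\qquad E_{\pm\pi}=x_V^{\pm1}F'[X,V\tp Y]
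$$
of $E$. The operators $D_{X,V}$ and $D_{Y,V}$ are $K$-morphisms. So, by Lemma \ref{Aprop}, these subspaces are stable under the residues of $A$ at $0$ and $\pm\pi$, respectively. Each of them therefore extends to a holomorphic flat subbundle near its pole, spanned by the solutions with regularized values in it.

Since $c_{X,V}$ preserves $F'$, the subbundles at $0$ and $\pi$ are matched by transport along $(0,\pi)$. The modules $V$ and $V^\theta$ have the same restriction to $K$, and $x_{V^\theta}=x_V^{-1}$. Since $c_{X,V^\theta}$ preserves $F'$, Lemma \ref{Aprop},\,2) shows that the subbundles at $0$ and $-\pi$ are matched along $(-\pi,0)$. Finally, $E_\pi=\tau E_{-\pi}$. We thus obtain a flat holomorphic subbundle $S$ near the real axis, with $S_{s+2\pi}=\tau S_s$. It extends to the two half-planes, where $A$ is regular.

By Lemma \ref{liouville}, $S$ is constant. This has two consequences:
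\begin{equation}\label{two}
F'[X\tp V,Y]=x_VF'[X,V\tp Y],\qquad A(s)E_0\subset E_0 .
\end{equation}

Take $K$-morphisms $\alpha\colon X\to X'\tp V$ and $\beta\colon V\tp Y\to Y'$. For $u\in U$ put
$$
\phi(u)=(1\tp\beta)\,u_V^{-1}(\alpha\tp1)\in\Hom(X\tp Y,X'\tp Y').
$$
By the first relation in (\ref{two}), the operator $\bigoplus_H\phi(e^{\pi iH})$ maps $F'[X,Y]$ to $F'[X',Y']$. By the Peter--Weyl theorem, the functions $\phi$ span a dense subspace of all continuous $K\times K$-equivariant functions with these values. The points $e^{\pi iH}$ lie in distinct double cosets and have stabilizers $K_H$. Hence the above operators span
$$
\bigoplus_H\Hom_{K_H}(X\tp Y^x,X'\tp Y'^x).
$$
Every $K_H$-type occurs in some $X$. It follows that $F'[X,Y]=\bigoplus_H(X\tp Y^x\tp N_H')^{K_H}$ for certain $K_H$-submodules $N'_H\subset N_H$.

All terms of (\ref{AH}) except the last one act trivially on $N_H$. So the second relation in (\ref{two}), taken for all $X$ and $Y$, says that $V\tp N'_H$ is stable under $\Omega^{\p_H}_{VN}$. Choosing a faithful $V$, we see that $N'_H$ is stable under $\p_H$.
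\end{proof}

\begin{corollary}\label{full}
The functor $\Q$ is fully faithful and takes values in $\HC_q$. Its essential image is closed under subquotients.
\end{corollary}
\begin{proof}
For fullness, apply the theorem to the graph of a morphism. The rest is immediate, because $\Q$ is exact and faithful.
\end{proof}

\begin{corollary}\label{unitary}
A module $N\in\HC(L_H)$ is unitarizable if and only if $\Q_H(N)$ is.
\end{corollary}
\begin{proof}
For an admissible module $F$, let $F^h$ be its Hermitian dual. Its multiplicity spaces are anti-dual to those of $F$. A $K$-morphism $\alpha$ acts on them by the adjoint of the action of $\alpha^*$, and its structure map is adjoint to $c^{-1}$. Invariant sesquilinear forms on $F$ are the morphisms $F\to F^h$.

Since $\bar\kappa=-\kappa$ and $x_V$ is unitary, Lemma \ref{Aprop},\,3) gives $\Q_H(N)^h=\Q_H(N^h)$. By Corollary \ref{full}, the invariant forms on $\Q_H(N)$ are exactly those induced on the spaces $(X\tp Y^x\tp N)^{K_H}$ by invariant forms on $N$. Such a form is positive definite for all $X,Y$ if and only if the form on $N$ is.
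\end{proof}

\section{Central elements and finiteness}
For $V\in\Cc$, let $P_V$ be the $G_{\R,q}$-module given by the free bimodule $\Bc\tp V\tp\Bc$. It represents the exact functor
$$
F\mapsto F\langle V\rangle=\Hom_K(V,F(\one))=F[\one,V^*].
$$
Any $X$ and $Y$ are summands of restrictions of $U$-modules $V_1$ and $V_2$, and $F[V_1,V_2]\simeq F[\one,V_1\tp V_2]$. So each functor $F\mapsto F[X,Y]$ is represented by a direct summand of some $P_V$.

An \emph{operation} is a linear map $F[X,Y]\to F[X',Y']$ that is natural in $F$. By the Yoneda lemma, operations are vectors in the representing module. That module is generated by its tautological vector, so every operation is a word. Denote by $\Ac_V$ the algebra of operations on $F\langle V\rangle$. The module $P_V$ is projective. Hence, for a simple $F$, the $\Ac_V$-module $F\langle V\rangle$ is zero or simple, and in the latter case it determines $F$.

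\subsection{Finite-dimensional modules}
For a $G_{\R,q}$-module $F$ and $V\in\Cc$, define
$$
\mathsf Y_{X,V}=c_{X,V}\circ F(q^{-D_{X,V}})\circ c_{X,V^\theta}^{-1}\circ q^{D_{F(X),V}}\in\End(F(X)\tp V).
$$
For $F=\Q_0(N)$, this is the counterclockwise monodromy of (\ref{eq0}) around $i$, based at $+\infty$. Indeed, read from the right, the four factors are the transports along a large upper semicircle, the negative axis, a small upper semicircle, and the positive axis.

For $W\in\Cc$, let $T^\pm_W$ be the functor $X\mapsto X\tp W$ with the following module structure. The map $(X\tp V)\tp W\to(X\tp W)\tp V$ is the braiding of $V$ and $W$ for $T^+_W$, and the inverse braiding for $T_W^-$, composed with associators. By the hexagon axiom, a composition of two functors of the form $T^+$ is again of this form.

\begin{lemma}\label{fd}
There are isomorphisms $T^+_W\simeq\Q_0(W)\simeq T^-_{W^\theta}$. Under the first of them, $\mathsf Y_{X,V}$ corresponds to the double braiding of $W$ and $V$.
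\end{lemma}
\begin{proof}
In the flat system (\ref{KZ}), move $W$ from $i$ to $1+i0$ along the unit circle. At $w=0$ this transport is $q^{-D_{X\tp V,W}/2}$, and at $w=\infty$ it is $q^{-D_{X,W}/2}\tp1$. So $q^{-D_{X,W}/2}$ is a natural isomorphism that intertwines $c_{X,V}$ with the transport in which $V$ passes just below $W$. The latter is an associator, followed by the half-turn $q^\Omega$ and an inverse associator. This is the structure map of $T^+_W$. The loop around $W$ becomes the full turn $q^{2\Omega}$.

For the second isomorphism, replace $(W,i)$ with $(W^\theta,-i)$ and move the point to $1-i0$.
\end{proof}

\begin{propn}\label{faithful}
An operation that vanishes on $\Q_0(W)$ for all $W\in\Cc$ is zero.
\end{propn}
\begin{proof}
We must show that the morphisms from $P_V$ to the modules $\Q_0(W)$ have zero common kernel. Regard $\Bc$ as an algebra of $U_q(\g)$-modules, through the braided equivalence of \cite{KL}. The bimodule of $T_W^\pm$ is $\Bc\tp W$, where $\Bc$ acts from the right after crossing $W$ with the corresponding sign. By Lemma \ref{fd}, a bimodule $\Bc\tp W_1\tp\dots\tp W_n$ with any choice of crossings has the form $\Q_0(W)$. The braiding identifies $P_V$ with $P_\one\tp V$ in the same sense. So it is enough to treat $P_\one=\Bc\tp\Bc$.

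Take $\Bc\tp W\tp W^*$ with opposite crossings on $W$ and $W^*$. Consider the morphism from $P_\one$ that sends $1\tp1$ to $1\tp\mathrm{coev}_W$. For one of the two choices of signs, naturality of the braiding shows that its components are the maps
$$
b\tp b'\mapsto b\,(ub'),\qquad u=(\mathrm{id}\tp\varphi)(\mathcal R_{21}\mathcal R).
$$
Here $\mathcal R$ is the universal R-matrix and $\varphi$ runs over the matrix coefficients of $W$. By factorizability \cite{BS}, the span of all these $u$ has the same image as $U_q(\g)$ in every finite-dimensional representation of type 1.

Let $\xi$ lie in the common kernel. The kernel is a $U_q(\g)$-submodule, so the multiplication of $\Bc$ kills $(1\tp u)\Delta(u')\xi$ for all $u,u'\in U_q(\g)$. These products span $U_q(\g)\tp U_q(\g)$. If $\xi\neq0$, it follows that $SS'=0$ for two simple submodules $S,S'\subset\Bc$, as $\Bc$ is multiplicity free. This is impossible, since $\Bc$ has no zero divisors.
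\end{proof}

Let $z_V\in\End(F(X))$ be the partial quantum trace of $\mathsf Y_{X,V}$ over $V$. Let $\Zc=\C[G]^G$ be the algebra spanned by the characters $\chi_V$.

\begin{corollary}\label{center}
The assignment $\chi_V\mapsto z_V$ defines a natural action of $\Zc$ by endomorphisms of all $G_{\R,q}$-modules. If an admissible $(\g,K)$-module $N$ has infinitesimal character $\Lambda$, then $z_V$ acts on $\Q_0(N)$ by $\chi_V(q^{2\Lambda})$.
\end{corollary}
\begin{proof}
For finite-dimensional $N$, Lemma \ref{fd} reduces the formula to the standard one for the partial trace of the double braiding. The Taylor coefficients of $\chi_V(q^{2\Lambda})$ in $\kappa$ are Weyl invariant polynomials in $\Lambda$, that is, central elements of $U(\g)$. So the proof of Lemma \ref{principle} extends the formula to all $N$.

Multiplicativity of $z_V$ in $V$, and its commutation with $c$, are identities between operations. They hold on $\Q_0(W)$ for simple $W\in\Cc$, hence everywhere by Proposition \ref{faithful}.
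\end{proof}

\subsection{Characters of the principal series}
Fix $V\in\Cc$. Let $\Delta$ be the finite set of $\delta\in\widehat M$ with $(V^*\tp\delta)^M\neq0$. Denote by $\pi_{\delta,\nu}$ the representation of $\Ac_V$ on
$$
\Q_0(I_0(\delta,\nu))\langle V\rangle=(V^*\tp\delta)^M,
$$
and put $\Theta_h(\delta,\nu)=\mathrm{Tr}\,\pi_{\delta,\nu}(h)$ for $h\in\Ac_V$.

Let $H$ be an interior point of a wall of $\Alc$. The linear reflection $\sigma$ parallel to this wall is realized by an element $k\in K_H$. Fact (b) and Proposition \ref{ps} give
\begin{equation}\label{sym}
\Theta_h(\delta,\nu-H/\kappa)=\Theta_h(k\delta,\sigma\nu-H/\kappa).
\end{equation}
Taking $h=1$, we see that $k$ preserves $\Delta$. Let $\widetilde W$ be the group of transformations of $\Delta\times\af_\C$ generated by these symmetries, for all walls. Its action on $\af_\C$ is that of the affine Weyl group, rescaled by the imaginary number $-1/\kappa$. In particular, every orbit meets the set
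\begin{equation}\label{dom}
\{(\delta,\nu-H/\kappa)\mid\delta\in\Delta,\ \nu\in\af,\ H\in\Alc\}.
\end{equation}
The subgroup of $\widetilde W$ that fixes $\Delta$ has finite index. So it contains the translations by a lattice $\Gamma\subset i\af$ of full rank, and $q^{2\Gamma}=1$. Let $\mathcal P$ be the algebra of regular functions on the union of tori $\Delta\times\af_\C/\Gamma$. The map $(\delta,\nu)\mapsto q^{2(\lambda_\delta+\nu)}$ to a maximal torus of $G$ is finite. It makes $\mathcal P$ a finitely generated $\Zc$-module.

\begin{propn}\label{finite}
All functions $\Theta_h$ belong to $\mathcal P$. There are $b_1,\dots,b_n\in\Ac_V$ such that
$$
\iota\colon\Ac_V\to\mathcal P^n,\qquad h\mapsto(\Theta_{hb_1},\dots,\Theta_{hb_n}),
$$
is an embedding of $\Zc$-modules. In particular, $\Ac_V$ is finitely generated over $\Zc$.
\end{propn}
\begin{proof}
By the proof of Proposition \ref{ps}, $\nu$ enters the equation only through the constant term $i\nu_V$. Near each end point, remove the pole by the unitary gauge $w^{-\kappa D}$. The remaining coefficient is bounded by a constant times $1+|\nu|$. Hence $c^{\pm1}$, and with them all words, are entire functions of $\nu$ of exponential type. The function $\Theta_h$ is also $\Gamma$-periodic. So it is a Laurent polynomial.

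By (a) and Theorem \ref{sub}, for each $\delta\in\Delta$ the representation $\pi_{\delta,\nu}$ is irreducible at some $\nu$. Choose the $b_j$ so that their images span the full matrix algebra at these points. Then they do so for generic $\nu$. If $\iota(h)=0$, it follows that $\pi_{\delta,\nu}(h)=0$ for all $\delta$ and $\nu$. By (c), $h$ vanishes on all $\Q_0(W)$, $W\in\Cc$. So $h=0$ by Proposition \ref{faithful}. The map $\iota$ is $\Zc$-linear by Corollary \ref{center}, and $\Zc$ is Noetherian.
\end{proof}

\begin{corollary}\label{adm}
Simple $G_{\R,q}$-modules are admissible. Irreducible unitary representations are admissible and algebraically simple.
\end{corollary}
\begin{proof}
We first show that $\Zc$ acts by a character. For a simple module this is Dixmier's form of the Schur lemma, because $P_V$ has multiplicity spaces of countable dimension. In a unitary representation, $z_V$ is bounded on each $F[X,Y]$ and commutes with all words. The set of words is closed under adjoints. So the spectral projections of the real and imaginary parts of $z_V$ define closed submodules, and irreducibility forces $z_V$ to be a scalar.

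Let $\mathfrak m\subset\Zc$ be the kernel of this character. A non-zero vector of $F\langle V\rangle$ generates a quotient of $P_V/\mathfrak mP_V$. This quotient is admissible, because $P_V\langle W\rangle$ is a direct summand of the finitely generated $\Zc$-module $\Ac_{V\oplus W}$. In the unitary case it is therefore closed. In either case it coincides with $F$. Finally, all submodules of an admissible unitary representation are closed.
\end{proof}

\section{The unitary dual}
\subsection{Jordan decomposition}
We can now prove the main results.

\begin{thm}\label{main1}
For every $0<q<1$, the quantization functor
$$
\Q\colon\bigoplus_{H\in\Alc}\HC(L_H)\longrightarrow\HC_q
$$
is an equivalence of categories.
\end{thm}
\begin{proof}
By Corollary \ref{full}, it is enough to realize each $F\in\HC_q$ as a subquotient of some $\Q(N)$. By Corollary \ref{adm}, $F$ is admissible. Splitting it under $\Zc$, we may assume that it is killed by a power $\mathfrak m^j$ of a maximal ideal. Choose $V$ such that $S\langle V\rangle\neq0$ for all simple subquotients $S$ of $F$. Then $F$ is a quotient of a finite sum of copies of $P_V$, and $F'\langle V\rangle\neq0$ for every non-zero submodule $F'\subset F$.

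Only finitely many points of the set (\ref{dom}) lie over $\mathfrak m$, because $\mathcal P$ is finite over $\Zc$ and $\Alc$ is bounded. Take the sum over these points,
$$
J_k=\bigoplus\Q_H\bigl(I_H(\delta,\nu)_k\bigr).
$$
Here $\nu$ is real, so $J_k$ belongs to the image of $\Q$.

Suppose that $h\in\Ac_V$ kills $J_k\langle V\rangle$. By Proposition \ref{ps}, the matrix function $\pi_{\delta,\nu}(h)$ vanishes to order $k$ at the chosen points. Then so do all $\Theta_{hb}$, $b\in\Ac_V$. By (\ref{sym}), they vanish to order $k$ at every point over $\mathfrak m$. Hence $\iota(h)\in\mathfrak m^l\mathcal P^n$, where $l$ tends to infinity with $k$. By Proposition \ref{finite} and the Artin--Rees lemma, we can fix $k$ so large that all such $h$ lie in $\mathfrak m^j\Ac_V$.

Let $P'\subset P_V$ be the common kernel of all morphisms $P_V\to J_k$. Under the identification $P_V\langle V\rangle=\Ac_V$, the space $P'\langle V\rangle$ is the annihilator of $J_k\langle V\rangle$. So it is killed by every morphism $P_V\to F$. By the choice of $V$, such a morphism kills all of $P'$. Therefore $F$ is a quotient of a finite sum of copies of $P_V/P'$. The latter module embeds in a finite sum of copies of $J_k$, since $J_k\langle V\rangle$ is finite dimensional.
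\end{proof}

\begin{thm}\label{main2}
For every $0<q<1$, the assignment $(H,N)\mapsto\Q_H(N)$ is a bijection onto the unitary dual of $G_{\R,q}$. Here $H$ runs over $\Alc$, and $N$ over the classes of irreducible unitary representations of $L_H$ with real infinitesimal character.
\end{thm}
\begin{proof}
By Corollary \ref{adm}, the irreducible unitary representations are the unitarizable simple objects of $\HC_q$. The inner product on such an object is unique up to a scalar, so unitary equivalence coincides with isomorphism. By Harish-Chandra's theorem, the same description holds for each $L_H$. Now apply Theorem \ref{main1} and Corollary \ref{unitary}.
\end{proof}

The $U_q(\kk)$-module underlying $\Q_H(N)$ has multiplicity spaces $(Y^x\tp N)^{K_H}$. So the multiplicities of $K$-types, composition series and extensions of $G_{\R,q}$-modules are all given by classical data. Unitarity of a simple module is decided by the algorithm of \cite{ALTV}, applied to $L_H$.

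For $SL(2,\R)$ the alcove is a segment, and each of its ends contributes a copy of $SL(2,\R)$; compare \cite{DD1}. For $SU(n,1)$ the ends contribute $SU(n,1)$ and $S(U(1,1)\times U(n-1))$. For $Sp(2n,\R)$ the vertices contribute the groups $Sp(2a,\R)\times Sp(2n-2a,\R)$, $0\leqslant a\leqslant n$.

\subsection{Drinfeld doubles and quantum conjugacy classes}
For $U=K\times K$, the alcove parameterizes the conjugacy classes of $K$, and $L_H$ is the centralizer in $K_\C$ of a point of the class.

\begin{corollary}\label{complex}
Let $K$ be a compact simply connected simple Lie group and $0<q<1$. The irreducible unitary representations of the Drinfeld double of $K_q$ are in bijection with the $K$-conjugacy classes of pairs $(t,N)$. Here $t\in K$, and $N$ is an irreducible unitary representation of the complex group $Z_{K_\C}(t)$ with real infinitesimal character. The $K_q$-types of the representation attached to $(t,N)$ are those of $\mathrm{Ind}_{Z_K(t)}^KN$.
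\end{corollary}

The trivial module $N$ gives an irreducible unitary representation with the isotypic components of the function algebra on the class of $t$, whether or not its centralizer is a Levi subgroup. More generally, the simple finite-dimensional modules $N=\Hom(X_\eta,X_\xi)$, where $X_\xi$ and $X_\eta$ are simple modules over the centralizer, have the isotypic components that are found in \cite{M} for the spaces $\Hom(M_{\lambda,\eta},M_{\lambda,\xi})$. By Corollary \ref{unitary}, the quantization of such an $N$ can be unitary only if $N$ is one dimensional. All other irreducible unitary representations come from bundles of infinite rank.

For $Sp(2n,\C)$, the centralizers are products of two symplectic groups and several general linear groups. For $G_2(\C)$ they are $G_2$, $SL_3$, $SO_4$, $GL_2$ and the maximal torus. The unitary duals of all these groups are known, \cite{V,B,Du}. So in these cases Corollary \ref{complex} is an explicit list.

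\subsection{Property (T)}
Call a simple module $F$ spherical if $F\langle\one\rangle\neq0$. By Theorem \ref{main1}, $F=\Q_H(N)$, where $N$ is the spherical subquotient of $I_H(1,\nu)$ for a real $\nu$. By Proposition \ref{ps}, $\Ac_\one$ acts on the line $F\langle\one\rangle$ by the character $\pi_{1,\nu-H/\kappa}$. The trivial representation $\Q_0(\C)$ corresponds to $H=0$ and $\nu=\rho_0$. We say that $G_{\R,q}$ has property (T) if this character is isolated, for pointwise convergence, among the characters of irreducible spherical unitary representations. For complex groups the next statement is due to Arano \cite{A1,A2}.

\begin{corollary}
$G_{\R,q}$ has property (T) if and only if $G_\R$ has it, that is, unless the Lie algebra of $G_\R$ is $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$.
\end{corollary}
\begin{proof}
In the two exceptional cases, $G_\R$ has a spherical complementary series with real $\nu\to\rho_0$. Its quantization converges to the trivial representation.

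Suppose that $G_\R$ has property (T). Let $\Q_{H_n}(N_n)$ be irreducible spherical unitary representations with parameters $\nu_n$, converging to the trivial one. The values of all $z_V$ converge, so the $\nu_n$ are bounded by Corollary \ref{center}. Pass to a subsequence with $(H_n,\nu_n)\to(H,\nu)$. Then the spherical subquotient of $\Q_H(I_H(1,\nu))$ is trivial. By Theorem \ref{main1}, $H=0$ and $\nu$ is conjugate to $\rho_0$ under the Weyl group.

For large $n$, the group $L_{H_n}$ is thus the centralizer of $H_n$, a Levi subgroup of $G_\R$. The vector $-H_n/\kappa\in i\af$ defines a unitary character of it. Twist $N_n$ by this character and induce unitarily to $G_\R$. The result contains the spherical representation with parameter $\nu_n-H_n/\kappa$, and these representations converge to the trivial one. By property (T) they are eventually trivial. Then $H_n=0$ and $N_n$ is trivial.
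\end{proof}

\appendix
\section{Comparison of two models}\label{App}
Here we prove Proposition \ref{models}, which is a part of the conjecture in \cite{DNTY1}. The input is the main theorem of \cite{DNTY2}: over $\C[[\log q]]$, the coaction of $U_q(\g)$ on $U_q(\kk)$ is twist equivalent to the quasi-coaction defined by (\ref{KZ}). In other words, the two pairs of categories are formally equivalent, with highest weights and the trivial object preserved. In the Hermitian case both sides vary in one-parameter families, and the standard coideal is the one that corresponds to (\ref{KZ}) as written. For a complex group, (\ref{KZ}) is, up to scalar terms, the ordinary KZ system at the points $0,\pm w_j$. The statement is then Drinfeld's theorem \cite{D}.

\begin{proof}[Proof of Proposition \ref{models}]
A module $C^*$-category generated by an object $\one$ is determined by the Hilbert spaces $\mathcal E_V=\Hom(\one,\one\tp V)$ and the isometries $\mathcal E_V\tp\mathcal E_W\to\mathcal E_{V\tp W}$ given by the associator, \cite{N}. In each model, choose orthonormal bases in the spaces $\mathcal E_{V_\lambda}$ and $\Hom(V_\eta,V_\lambda\tp V_\mu)$, where $\lambda,\mu,\eta$ are dominant weights. These spaces have the classical dimensions for all $0<q\leqslant1$, \cite{Le,DM}. So the bases can be chosen real analytic in $q$, including the point $q=1$.

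Let $\phi_1(q)$ and $\phi_2(q)$ be the lists of matrix elements of the associator of $\Cc$ and of the above isometries, in the two models. They are real analytic in $q$. The changes of bases form a compact group $\mathcal G$, a product of unitary groups. We have to show that $\phi_1(q)$ and $\phi_2(q)$ lie in one $\mathcal G$-orbit.

By unitarity, the complex conjugate list $\bar\phi_j$ consists of the matrix elements of the inverse associators in the dual bases. Any equivalence, unitary or not, transforms it by the contragredient rule. So the formal equivalence gives a $\C[[\log q]]$-point of the complexification of $\mathcal G$ that takes the Taylor series of $(\phi_1,\bar\phi_1)$ to that of $(\phi_2,\bar\phi_2)$.

Let $I$ be a $\mathcal G$-invariant polynomial in finitely many entries of $(\phi,\bar\phi)$. It is invariant under the complexified group. Hence $I(\phi_1,\bar\phi_1)$ and $I(\phi_2,\bar\phi_2)$ have the same Taylor series at $q=1$. Being analytic, they agree for all $0<q\leqslant1$.

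Invariant polynomials separate the orbits of a compact group in a finite-dimensional real representation. So, for each finite set of weights, some element of $\mathcal G$ matches the entries of $\phi_1(q)$ and $\phi_2(q)$ labelled by these weights. The sets of such elements are closed and have the finite intersection property. By compactness, one element of $\mathcal G$ matches all entries.
\end{proof}

\end{document}
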